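# Yau's conjecture on minimal hypersurfaces in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed Riemannian manifold of dimension $n+1\ge 3$ contains infinitely many closed embedded minimal hypersurfaces, smooth outside a set of dimension at most $n-7$. No genericity or curvature assumption is made. More precisely, for large $L$ there are at least $cL^{n/2}$ connected ones of area at most $L$.

## 1. Introduction

Throughout, $(M^{n+1},g)$ is a smooth closed connected Riemannian manifold with $n\ge2$. A *minimal hypersurface* is the support $\Gamma$ of a nonzero stationary integral $n$-varifold which is a smooth embedded hypersurface outside a closed set $\operatorname{sing}\Gamma$ of Hausdorff dimension at most $n-7$. This set is empty if $n\le6$. We call $\Gamma$ *stable* if its regular part $\operatorname{reg}\Gamma$ is stable, and we write $|\Gamma|=\mathcal H^n(\Gamma)$.

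Yau [Y] conjectured that every closed three-manifold contains infinitely many minimal surfaces. The best previous results on this question and its higher-dimensional form are as follows.

- One minimal hypersurface exists in every dimension, by Almgren, Pitts [P] and Schoen–Simon [SS].
- For $n\le6$ there are infinitely many for every metric. Marques–Neves [MN] proved this when any two minimal hypersurfaces intersect, and Song [S1] proved it in general. Song [S2] then obtained infinitely many saddle points, and a dichotomy for manifolds thick at infinity, again for $n\le6$.
- For $n\le6$ and generic metrics, much more is known [IMN, CM, Z]. Stevens–Sun [StS] showed, for $n\le 6$ and any metric, that either the areas of connected minimal hypersurfaces are unbounded or there are uncountably many stable ones.
- For $n\ge7$, Y. Li [Li] obtained infinitely many for generic metrics.

Let $N(L)\le\infty$ be the number of connected minimal hypersurfaces of area at most $L$. Let $N_s(L)$ be the number of stable ones among them.

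**Theorem 1.1.** *Every closed Riemannian manifold of dimension $n+1\ge3$ contains infinitely many connected minimal hypersurfaces. More precisely, there is $c=c(M,g)>0$ such that for all large $L$,*
$$
\bigl(1+N_s(L)\bigr)\sum_{m\ge1}N(L/m)\ \ge\ cL^{n+1}
\qquad\text{and}\qquad N(L)\ \ge\ cL^{n/2}.
$$
*If only finitely many are stable, then $N(L)\ge cL^n$ for large $L$, and $\limsup_{L\to\infty}N(L)/L^{n+1}>0$.*

To my knowledge, the first assertion is new for $n\ge7$, and a polynomial lower bound valid for every metric is new in all dimensions. Noncompact manifolds are not treated here.

**Method.** The volume spectrum $\omega_p$ grows like $p^{1/(n+1)}$. If every $\omega_p$ were a multiple of the area of a *connected* hypersurface, the counting argument of [MN] would apply. Song handles the disconnected case with smooth foliations near stable hypersurfaces and with cylindrical ends. We use neither. Instead we show that every short interval containing enough widths contains a multiple of the area of a connected hypersurface (Theorem 6.1). There are three steps.

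1. A disconnected minimal hypersurface determines an attractor $D$ of the level set flow whose boundary it does not cross.
2. An Allen–Cahn gradient trajectory that lingers near this hypersurface never crosses $\partial D$ afterwards, in the limit $\varepsilon\to0$. This holds on arbitrarily long time scales.
3. A bounded number of Lusternik–Schnirelmann constraints forces high density at a point of $\partial D$. A non-crossing flow must then contain many whole copies of a component of $\partial D$. These copies can be erased, which pushes the family below its width.

Several ingredients are borrowed. The use of prescribed mean curvature minimizers, mean convex smoothing and the level set flow follows Gromov [Gr] and Song [S2]. Bisecting small balls and cancelling sheets are ideas of Gromov and Guth [Gut]. Chen–Gaspar [CG] studied Allen–Cahn trajectories joining minimal surfaces. Lemma 7.1 is a version of a theorem in [MN], proved by the perturbation argument of [S2, §6].

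## 2. Known results

We identify an integral varifold with its weight measure and write $[\Gamma]=\mathcal H^n\llcorner\Gamma$. The distance to a set $Z$ is $d_Z$. Round balls have positive mean curvature $H$. Constants $c_n,C_n>0$ depend only on $n$. On the compact space $\mathcal M_L$ of measures of mass at most $L$, weak convergence is metrized by
$$\mathbf d(\mu,\nu)=\sup\{|\mu(\phi)-\nu(\phi)|:\ |\phi|\le1,\ |\nabla\phi|\le1\}.$$

### Stationary varifolds

**(V1)** A nonzero stationary integral varifold has mass at least $a_0=a_0(M,g)>0$, so its support has finitely many components. When such varifolds converge, their supports converge in the Hausdorff distance. Integral varifolds with bounded mass and total first variation tending to zero subconverge to a stationary integral varifold [A].

**(V2)** If a stationary integral varifold lies on one closed side of a smooth connected minimal hypersurface and touches it, then its support contains that hypersurface [SW]. This holds locally. If the supports of two stationary integral varifolds meet in an $\mathcal H^{n-2}$-null set, they are disjoint [I4].

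**(V3)** A stable minimal hypersurface is regular wherever a tangent cone is supported in a hyperplane [SS]. In particular, it is regular wherever a ball in its complement touches it.

**(V4)** Suppose $g_j\to g$ smoothly. Then $g_j$-minimal hypersurfaces of bounded area and Morse index subconverge, in the Hausdorff distance and as varifolds with multiplicity, to a $g$-minimal hypersurface. For $n\le6$ see [Sh]. For $n\ge7$ this is the compactness theorem of [SS], applied away from the finitely many points where index concentrates; see also [D1].

A cutoff argument shows that a smooth hypersurface $S$ with $H=0$, $\dim(\overline S\setminus S)\le n-7$ and $\mathcal H^n(S\cap B_r)\le Cr^n$ is stationary across $\overline S\setminus S$. With (V2), this implies that a connected minimal hypersurface $\Sigma$ has connected regular part. Consequently:

- $M\setminus\Sigma$ has at most two components;
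- a stationary integral varifold supported on $\Sigma$ equals $m[\Sigma]$ for an integer $m$;
- by unique continuation, distinct connected minimal hypersurfaces meet in an $\mathcal H^n$-null set.

**Lemma 2.1.** *Let $\Sigma$ be a connected minimal hypersurface and $V$ a stationary integral varifold. Suppose that near each regular point of $\Sigma$, $V$ is a sum of two stationary integral varifolds supported on the two closed sides of $\Sigma$. Then $V=k[\Sigma]+V'$, where $k\ge0$ is an integer and $\operatorname{spt}V'\cap\Sigma=\emptyset$.*

*Proof.* If a local summand touches $\Sigma$, it contains $\Sigma$ locally by (V2), so we can subtract $[\Sigma]$ from it. After finitely many subtractions neither summand touches $\Sigma$. Thus $V=k[\Sigma]$ near each regular point. The integer $k$ is locally constant, hence constant. The stationary integral varifold $V-k[\Sigma]$ meets $\Sigma$ only in $\operatorname{sing}\Sigma$, so it misses $\Sigma$ by (V2). ∎

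### Mean curvature flow

For (F1)–(F3) see [I1, I3, HW].

**(F1)** The level set flow $\mathcal F_t$ is an inclusion-preserving semigroup on compact sets, with closed spacetime tracks. It commutes with decreasing intersections. Disjoint compact sets have disjoint flows, and the flow of their union is the union of their flows.

**(F2)** An integral Brakke flow $(\mu_t)$ supported in $Z$ at time $s$ is supported in $\mathcal F_{t-s}(Z)$ at time $t>s$. Its spacetime support $\mathcal Z=\operatorname{spt}(\mu_t\,dt)$ cannot make first contact with a smooth moving region at a point where the boundary advances strictly slower than by mean curvature.

**(F3)** Embed $M$ isometrically in a Euclidean space. For $s<t$ put
$$\Theta(x,t;s)=\int(4\pi(t-s))^{-n/2}e^{-|y-x|^2/4(t-s)}\,d\mu_s(y).$$
Then $e^{C(t-s)}\Theta(x,t;s)$ is nonincreasing in $s$. Its limit as $s\uparrow t$ is the Gaussian density $\Theta(x,t)$. The clearing-out lemma gives $c>0$ such that $(x,t)\in\mathcal Z$ implies $\mu_{t-cr^2}(B_r(x))\ge cr^n$ for small $r$.

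**(F4)** (White [W, Theorem 11.1].) Let $R\subsetneq M$ be a compact smooth domain with $H>0$. Then $\mathcal F_t(R)$ decreases in $t$ and lies in $\operatorname{int}R$ for $t>0$. The boundary of $\bigcap_t\mathcal F_t(R)$ is empty or a stable minimal hypersurface. This holds in all dimensions.

### The Allen–Cahn equation

For $u\in H^1(M)$ with $|u|\le1$, put
$$\mu_u=\frac1\sigma\Bigl(\frac\varepsilon2|\nabla u|^2+\frac{(1-u^2)^2}{4\varepsilon}\Bigr)d\mathrm{vol},\qquad E_\varepsilon(u)=\mu_u(M),\qquad\sigma=\frac{2\sqrt2}3 .$$
Let $\Phi_t$ be the semiflow of $\partial_tu=\Delta u+\varepsilon^{-2}(u-u^3)$. It is odd and preserves the condition $|u|\le1$. Along a solution,
$$\frac d{dt}\mu_t(\phi)=-\frac\varepsilon\sigma\int\bigl(\phi\,u_t^2+u_t\nabla\phi\cdot\nabla u\bigr).$$
If the energy is at most $L$ and $\delta=\mu_s(M)-\mu_{s+1}(M)$, Cauchy–Schwarz therefore gives
$$\mathbf d(\mu_s,\mu_t)\le\delta+\sqrt{2L\delta}\qquad(s\le t\le s+1).\tag{2.1}$$

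**(A1)** Let $u_j$ be solutions on $[0,\infty)$ with $\varepsilon_j\to0$, $|u_j|\le1$ and energy at most $L$. Let $b_j\to\infty$. Along a subsequence, $\mu_{u_j(b_j+t)}\to\mu_t$ for every $t\in\mathbb R$, and $(\mu_t)$ is an integral Brakke flow. See [I2, So, T, PP], and [CG, §2.1] for this formulation on closed manifolds. We call $(\mu_t)$ a *limit flow at the times $b_j$*. It also satisfies (2.1).

**(A2)** Let $v_j$ be critical points of $E_{\varepsilon_j}$ with $\varepsilon_j\to0$, bounded energy and index at most $I$. Then $\mu_{v_j}$ subconverges to a stationary integral varifold. Its support is empty or a minimal hypersurface of index at most $I$ [HT, TW, Gua, Ga].

**(A3)** Let $B$ be a small geodesic ball of radius $r$. If $\varepsilon_j\to0$, $|u_j|\le 1$ and $\int_Bu_j=0$, then $\liminf\mu_{u_j}(B)\ge c_nr^n$. This follows from the Modica–Mortola theorem [Mo] and the relative isoperimetric inequality.

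A *$p$-family* is a compact symmetric set $A\subset\{u\in H^1:|u|\le1,\ u\ne0\}$ such that $w^p\ne0$ in Čech cohomology. Here $w\in H^1(A/\pm;\mathbb Z_2)$ is the class of the double cover. We use two standard properties of this cohomological index.

- An odd continuous image of a $p$-family, in the same function space, is a $p$-family.
- The zero set of an odd continuous map from a $(p+K)$-family to $\mathbb R^K$ is a $p$-family.

Put $c_\varepsilon(p)=\inf_A\max_AE_\varepsilon$, where $A$ ranges over the $p$-families.

**(A4)** The limit $\omega_p=\lim_{\varepsilon\to0}c_\varepsilon(p)$ exists [D2] and satisfies $0<\omega_p\le Cp^{1/(n+1)}$. For small $\varepsilon$, $c_\varepsilon(p)$ is the energy of a critical point of index at most $p$ [GG].

**From now on we fix $L$ and assume $N(L)<\infty$.** Otherwise the inequalities of Theorem 1.1 hold trivially at $L$.

## 3. Traps

A *trap* is a compact set $Q\subsetneq M$ with two properties.

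1. For some connected stable minimal hypersurface $\Sigma$ with $|\Sigma|\le L$, the set $Q$ is either $\Sigma$ or the union of $\Sigma$ with a component of $M\setminus\Sigma$.
2. $Q$ has arbitrarily small compact neighborhoods with smooth boundary and $H>0$.

There are at most $3N_s(L)$ traps. The next lemma produces the neighborhoods.

**Lemma 3.1.** *Let $\Omega$ be open in a closed Riemannian $(n+1)$-manifold, and let $P$ denote perimeter in $\Omega$. Let $F\subset\Omega$ be open. Suppose its boundary $\partial F$ in $\Omega$ is a compact minimal hypersurface, with $F$ on exactly one side at each regular point. Let $\Sigma$ be a component of $\partial F$, and put $U_\rho=\{d_\Sigma<\rho\}$.*

*Assume that for small $\rho$, $F$ is the unique minimizer of $P$ among sets $G$ with $F\subset G\subset F\cup U_\rho$. Then $\Sigma$ is stable. Moreover, for each small $\rho$ there is an open set $F'$ with $F\cup\Sigma\subset F'\subset F\cup U_\rho$ whose boundary consists of $\partial F\setminus\Sigma$ and a smooth closed hypersurface in $U_\rho$ with $H>0$.*

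*Proof.* The second variation is nonnegative for outward variations. It has the same value on $\phi$ and $|\phi|$, so $\Sigma$ is stable.

*Step 1: a boundary of constant mean curvature.* Let $\eta>0$. Cover $\operatorname{sing}\Sigma$ by finitely many balls with $\sum r_i^n$ small, and push the rest of $\Sigma$ slightly outward. This gives a set in $F\cup U_\rho$ that contains $F\cup U_s$ for all small $s>0$ and has perimeter at most $P(F)+\eta$. Fix such an $s\ll\eta$. Let $G$ minimize
$$P(G)-\eta\operatorname{vol}(G)\qquad\text{among sets with}\qquad F\cup U_s\subset G\subset F\cup U_\rho .$$
We use the representative whose boundary is the support of its perimeter measure.

By uniqueness, $G\to F$ in $L^1$ as $\eta\to0$. Away from $F\cup U_{\rho/4}$ we may remove small balls from $G$, so $G$ has uniform lower volume density there. Fixing $\eta$ small, we get $G\subset F\cup U_{\rho/2}$. Put $S=\partial G\cap U_\rho$, a compact set.

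Any smooth region contained in $G$ and touching $S$ has $H\ge\eta$ at the contact point. Otherwise we could make the contact strict, push the region slightly across $S$, and add it to $G$. By the divergence theorem this would lower the functional.

We use Calabi's support functions. Let $y$ be at small distance $t>0$ from a closed set $Z$, and suppose $Z$ is a smooth hypersurface near a nearest point $x$. Bend $Z$ near $x$ away from $y$, changing each principal curvature by $\eta/4n$. The distance $\tilde d$ to the bent piece is smooth near $y$. It satisfies $\tilde d\ge d_Z$ there, with equality at $y$. The Riccati equation gives
$$\Delta\tilde d(y)\le H_Z(x)+\eta/4+Ct,\tag{3.1}$$
where $H_Z$ is the divergence of the unit normal pointing toward $y$.

Apply this to $Z=\Sigma$ and a point $y$ with $d_\Sigma(y)=s$. The nearest point is regular by (V3). The region $\{\tilde d<s\}\subset U_s\subset G$ has $H<\eta$ at $y$, so $y\notin S$. Thus $S$ touches neither obstacle. By the regularity theory for minimizers, $S$ is smooth with $H=\eta$ wherever a ball touches it.

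*Step 2: smoothing.* Call a smooth function *strictly $n$-convex* if its Hessian has positive trace on every $n$-plane. For small $\tau<s/4$, let $A=\{y\in G:\tau\le d_S(y)\le3\tau\}$. At each $y\in A$, (3.1) gives a support function for $d_S$ with $\Delta\tilde d(y)\le-\eta/2$. The pairs $(y,x)$ form a compact set, and every such $x$ is regular. So these functions can be chosen on balls of a fixed radius with uniform $C^3$ bounds.

At $y$, the Hessian of $e^{-\lambda\tilde d}$ has eigenvalues that are a common positive multiple of $\lambda,\kappa_1,\dots,\kappa_n$. The $\kappa_i$ are uniformly bounded, and $\sum\kappa_i\ge\eta/2$. For a fixed large $\lambda$, these functions are therefore strictly $n$-convex on balls $B_r(y)$ of a fixed radius.

Put $f=e^{-\lambda d_S}$. Subtracting a fixed small multiple of $\operatorname{dist}(\cdot,y)^2$ gives strictly $n$-convex functions $f_y\le f$ on $B_r(y)$ with $f_y(y)=f(y)$. For all small $\delta>0$, independently of $y$, we have $f_y\le f-4\delta$ near $\partial B_r(y)$.

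Choose finitely many $f_y$ whose maximum exceeds $f-\delta$ on $A$. Their regularized maximum $\tilde f$ at scale $\delta$ is smooth near $A$, and $|\tilde f-f|\le\delta$. It is strictly $n$-convex, because the regularized maximum is convex and has nonnegative partial derivatives with sum one. Take a regular value $c$ near $e^{-2\lambda\tau}$. For small $\delta$, the level $\{\tilde f=c\}$ is a closed hypersurface in the interior of $A$, and $\{\tilde f<c\}$ has $H>0$ along it. Cutting $G$ off at this level gives $F'$. ∎

**Proposition 3.2.** *Let $\Gamma$ be a disconnected minimal hypersurface with $|\Gamma|\le L$. There is a trap $Q$ such that each component of $\Gamma$ is contained in $Q$ or disjoint from $Q$.*

*Proof.* Let $\Gamma_1,\dots,\Gamma_k$ be the components, so $k\ge2$. Mod 2 intersection numbers with them define a $\mathbb Z_2^k$-cover $\widehat M\to M$, in which crossing $\Gamma_i$ changes the $i$-th coordinate. Singularities cause no difficulty, since loops and their homotopies can avoid them.

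Identify each component $W$ of $M\setminus\Gamma$ with $W\times\{0\}\subset\widehat M$. Its boundary there is a union of components of the preimage of $\Gamma$, which we call the *sides* of $W$. The set $W$ lies on only one side of each of them. Each $\Gamma_i$ gives either two sides of area $|\Gamma_i|$ or one side of area $2|\Gamma_i|$.

Call a side $e$ of $W$ *small* if another side of $W$ has area at least $|e|$. All sides together have area $2|\Gamma|$, so a small side has $|e|\le L$.

Fix a small side $e$ of $W$. Let $\Omega$ be a thin connected neighborhood of $\overline W$ in $\widehat M$. Let $F_0$ be the part of $\Omega\setminus\overline W$ near $e$. Minimize perimeter in $\Omega$ among sets $F$ with $F_0\subset F\subset F_0\cup W$, up to null sets.

Near a regular point of $e$, the set $F_0$ minimizes perimeter. For any competitor $G$ to a minimizer $F$ in a small ball there,
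$$P(G)\ge P(G\cup F_0)+P(G\cap F_0)-P(F_0)\ge P(F).$$
Taking complements gives the same conclusion at the other sides. So $F$ is an unconstrained local minimizer away from the singular points of the sides. Comparison with $F\cup B_r$ or $F\setminus B_r$ gives $P(F;B_r)\le Cr^n$ everywhere. Hence $\partial F$ is a minimal hypersurface.

By Lemma 2.1, each component of $\partial F$ is a side or lies in $W$. Those in $W$ have area at most $|e|\le L$. Since $N(L)<\infty$, there are only finitely many minimizers, so each is isolated in $L^1$.

Suppose some minimizer has a boundary component $\Sigma\subset W$. Apply Lemma 3.1 to $F$ and to $\Omega\setminus\overline F$. This shows that $Q=\Sigma$ is a trap, and it is disjoint from $\Gamma$.

Otherwise every minimizer is $F_0$ or $F_0\cup W$. Since $e$ is small, $F_0$ is a minimizer. By Lemma 3.1, $e$ is stable, and hence so is the component of $\Gamma$ below it. Also $e$ has arbitrarily thin collars in $\overline W$ whose boundary in $W$ is smooth with $H>0$. We may assume this for every small side.

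Form a connected graph with a vertex for each $W$, an edge for each $\Gamma_i$ with two sides, and a half-edge for each $\Gamma_i$ with one side.

If the graph has a cycle, possibly a loop, let $\Sigma$ be an edge of least area on it. Both sides of $\Sigma$ are small. Their collars together form neighborhoods of $\Sigma$ in $M$, so $Q=\Sigma$ works.

Suppose there is no cycle. Since $k\ge2$, some $W$ has at least two sides, hence a small side $e$. Let $\Sigma$ be the component of $\Gamma$ below $e$. If $e$ is its only side, take $Q=\Sigma$. Otherwise $\Sigma$ separates $M$. Take $Q$ to be the union of $\Sigma$ with the component of $M\setminus\Sigma$ not containing $W$. ∎

## 4. Flows that do not cross an attractor

For each trap $Q$, fix a compact smooth neighborhood $R\subsetneq M$ with $H>0$. Choose it disjoint from the finitely many connected minimal hypersurfaces of area at most $L$ that miss $Q$. The *attractor* of $Q$ is
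$$D=\bigcap_{t\ge0}\mathcal F_t(R).$$
By (F2):

**(D)** *An integral Brakke flow supported in $R$ for all $t\le0$ is supported in $D$ for all $t\le 0$. In particular, a stationary integral varifold supported in $R$ is supported in $D$.*

Since $Q$ contains a minimal hypersurface, $D\ne\emptyset$. By (F1) and (F4), $\mathcal F_t(D)=D\subset\operatorname{int}R$, and $\partial D$ is a minimal hypersurface.

Let $\mathcal S=\mathcal S_D$ be the set of stationary integral varifolds $V$ of mass at most $L$ for which $\operatorname{spt}V\setminus D$ is closed. No regularity is assumed of them. Proposition 3.2, the choice of $R$, and (D) give:

**(S)** *A stationary integral varifold of mass at most $L$ whose support is a disconnected minimal hypersurface belongs to $\mathcal S_D$ for the attractor $D$ of some trap.*

Fix one attractor $D$ for the rest of this section. Call a limit flow *split* if $\mathcal Z\setminus(D\times\mathbb R)$ is closed.

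**Lemma 4.1.**

(a) *Let $V_j$ be integral varifolds of mass at most $L$, with total first variation tending to zero and $\operatorname{spt}V_j\setminus D$ closed. Then a subsequence converges to an element of $\mathcal S$.*

(b) *There is $r>0$ such that $\{d_D\le3r\}\subset R$ and no element of $\mathcal S$ has mass in $\{0<d_D<3r\}$.*

*Proof.* (a) The restrictions of $V_j$ to $D$ and to $M\setminus D$ have disjoint compact supports. By (V1), each subconverges to a stationary integral varifold. The first limit is supported in $D$.

Near a regular point of $\partial D$, the second restriction is the sum of its parts on the two sides of $\partial D$. Each part has first variation tending to zero there. So the second limit $V'$ satisfies the hypothesis of Lemma 2.1 along every component of $\partial D$. Hence $\operatorname{spt}V'\setminus D$ is closed.

(b) Suppose not. Taking components, we find stationary integral varifolds $V_j$ of mass at most $L$ with connected supports, disjoint from $D$, whose distance to $D$ tends to zero. By (a) they subconverge to some $V\in\mathcal S$. By Hausdorff convergence, $\operatorname{spt}V$ is connected and meets $D$. It is therefore contained in $D$. Then $\operatorname{spt}V_j\subset R$ for large $j$, contradicting (D). ∎

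**Lemma 4.2.** *There are $\theta,\kappa>0$ such that the following hold for limit flows of mass at most $L$.*

(a) *If $\mathbf d(\mu_t,\mathcal S)\le\theta$ for all $t\le0$, the flow is split.*

(b) *If the flow is split and $\mu_t(M)-\mu_{t+1}(M)<\kappa$, then $\mathbf d(\mu_t,\mathcal S)<\theta/2$.*

*Proof.* (a) For small $\theta$, Lemma 4.1(b) and clearing out show that $\mathcal Z$ misses $\{r\le d_D\le2r\}\times(-\infty,0]$. For $t\le0$, the part in $\{d_D<r\}$ is thus a Brakke flow in $R$. By (D) it is supported in $D$.

Put $Z=\{d_D\ge2r\}$. The whole flow is supported in $D\cup Z$ for $t\le0$. By (F1) and (F2), it is supported in the disjoint union $D\cup\mathcal F_t(Z)$ for $t\ge0$. So it is split.

(b) Suppose not. After translating time, there are split limit flows $\mu^j$ whose mass drop on $[0,1]$ tends to zero, with $\mathbf d(\mu_0^j,\mathcal S)\ge\theta/2$. Brakke's inequality gives $t_j\in[0,1]$ at which $\mu^j_{t_j}$ is integral and $\int|H|^2d\mu^j_{t_j}\to0$. By Lemma 4.1(a), $\mathbf d(\mu^j_{t_j},\mathcal S)\to0$. This contradicts (2.1). ∎

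The next proposition places no upper bound on $b_j-a_j$.

**Proposition 4.3.** *Let $u_j$ be as in (A1). Call times $a_j$* good *if there are $T_j\to\infty$, with $T_j\le a_j$, such that*
$$\mathbf d(\mu_{u_j(t)},\mathcal S)<\theta\qquad\text{for all }t\in[a_j-T_j,a_j].$$
*If the times $a_j$ are good and $b_j\ge a_j$, then every limit flow at the times $b_j$ is split.*

*Proof.* Suppose a limit flow $\mu$ at the times $b_j$ is not split. We pass to subsequences freely. By Lemma 4.2(a), there is a first time $\tau_j\in(a_j,b_j]$ at which the distance to $\mathcal S$ equals $\theta$. Let $\nu$ be a limit flow at the times $\tau_j$. It is split by Lemma 4.2(a).

If $b_j-\tau_j$ had a finite limit, the spacetime measures of $\mu$ and $\nu$ would be translates, and $\mu$ would be split. So $b_j-\tau_j\to\infty$.

Since $\mathbf d(\nu_0,\mathcal S)=\theta$, Lemma 4.2(b) gives $\nu_0(M)-\nu_1(M)\ge\kappa$.

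On the other hand, $\delta_l=\nu_l(M)-\nu_{l+1}(M)$ tends to zero as $l\to\infty$. So there is $l_0\ge1$ such that for all integers $l\ge l_0$,
$$\mathbf d(\nu_l,\mathcal S)<\theta/2,\qquad \delta_l+\sqrt{2L\delta_l}<\theta/2 .$$
Fix an integer $l_1>l_0$. By (2.1), for large $j$ we have $\mathbf d(\mu_{u_j(t)},\mathcal S)<\theta$ on $[\tau_j+l_0,\tau_j+l_1]$. Letting $l_1$ grow slowly with $j$, we obtain good times $a_j'\in[\tau_j+1,b_j]$. For large $j$,
$$E_{\varepsilon_j}(u_j(a_j'))\le E_{\varepsilon_j}(u_j(a_j))-\kappa/2 .$$
Repeating this argument more than $2L/\kappa$ times gives negative energy, a contradiction. ∎

**Lemma 4.4.** *Let $\mu$ be a split limit flow, $\Sigma$ a component of $\partial D$, and $x\in\operatorname{reg}\Sigma$. If $\Theta(x,1)\ge k$ for an integer $k\ge1$, then $\mu_0\ge k[\Sigma]$.*

*Proof.* The restriction $\nu_t=\mu_t\llcorner D$ is an integral Brakke flow with the same density at $(x,1)$. We consider it for $t<1$, and let $\mathcal Z$ denote the closure of its spacetime support. Thus $(x,1)\in\mathcal Z$.

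Let $U\Subset\operatorname{reg}\Sigma$ be a small disc. In Fermi coordinates $(y,z)$ over it, we may assume $D\subset\{z\ge0\}$. We claim:
$$y\in U,\ (y,t)\in\mathcal Z\quad\Longrightarrow\quad U\times(-\infty,t)\subset\mathcal Z.\tag{4.1}$$

Suppose $(y_0,t_0)\notin\mathcal Z$, with $y_0\in U$ and $t_0<t$. Let $J=\Delta_\Sigma+q$ be the Jacobi operator. Solve $\partial_sw=Jw$ on $U\times[t_0,t]$ with zero boundary values. Take as initial value a nonzero bump function $w\ge0$ supported very near $y_0$. Then $w(y,t)>0$.

Put $\tilde w=w-\tau e^{C(s-t_0)}$, with $C>\sup_Uq$ and $\tau>0$ small. Then $\partial_s\tilde w<J\tilde w$, $\tilde w<0$ on $\partial U$, and $\tilde w(y,t)>0$. For small $\lambda>0$, the boundary of the region $\{z\le\lambda\tilde w\}$ advances strictly slower than by mean curvature. In the coordinate neighborhood, this region misses $\mathcal Z$ at time $t_0$, and it misses $\mathcal Z$ over $\partial U$. But it contains $(y,t)$ in its interior. This contradicts (F2) and proves (4.1).

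Since $\operatorname{reg}\Sigma$ is connected, (4.1) gives $\Sigma\times(-\infty,1)\subset\mathcal Z$. By clearing out, $\nu_t$ has positive lower density at every point of $\Sigma$ for every $t<1$. Integrality gives $\nu_t\ge[\Sigma]$ for almost every $t<1$. Brakke flows can only jump downward, so this holds for every $t<1$.

By locality of the mean curvature of integral varifolds [Me], the mean curvature of $\nu_t$ vanishes almost everywhere on $\Sigma$, for almost every $t$. So subtracting $[\Sigma]$ changes neither side of Brakke's inequality. Thus $\nu_t-[\Sigma]$ is an integral Brakke flow in $D$ for $t<1$, with density $\Theta(x,1)-1$ at $(x,1)$. We can repeat the argument $k$ times. ∎

## 5. Two operations on families

The first operation erases sheets. The constant $k_0$ must not depend on the hypersurfaces or on their number.

**Lemma 5.1.** *There is an integer $k_0=k_0(n,a_0)$ with the following property. Let $\Sigma_1,\dots,\Sigma_q$ be distinct connected minimal hypersurfaces, and let $0<\eta<1$. There is an open set $\mathcal O\subset\mathcal M_L$ containing each set*
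$$\mathcal C_i=\{\mu\in\mathcal M_L:\mu\ge k_0[\Sigma_i]\},$$
*and for every small $\varepsilon$ there is an odd $H^1$-continuous map $\Psi$ on $\{|u|\le1,\ E_\varepsilon(u)\le L\}$, such that $|\Psi u|\le1$ and*
$$E_\varepsilon(\Psi u)\le E_\varepsilon(u)+\eta\ \text{ for all }u,\qquad E_\varepsilon(\Psi u)\le E_\varepsilon(u)-2\ \text{ if }\mu_u\in\mathcal O.$$

*Proof.* For each $i$, choose a compact subset of $\operatorname{reg}\Sigma_i\setminus\bigcup_{j\ne i}\Sigma_j$ of area at least $a_0/2$. For small $r$, a maximal $20r$-separated subset of it gives $J_i$ coordinate boxes $\{|y|<2r,\ |z|<2r\}$ with $J_ir^n\ge c_na_0$. We may assume that all the boxes are disjoint and nearly Euclidean, and that $\Sigma_i=\{z=0\}$ in its own boxes.

Fix a small $h>0$. In one box, for $0\le s\le r$, put $\beta_s(y)=h(s-|y|)_+$ and
$$\psi_s(y,z)=\bigl(y,\ z+\operatorname{sgn}(z)\,\beta_s(y)(1-|z|/r)_+\bigr).$$
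This map opens the slit $\{z=0,\ |y|\le s\}$. It is injective off the slit, its image there omits the open lens $\{|z|<\beta_s(y)\}$, and $D\psi_s=\mathrm{Id}+O(h)$.

Let $\phi_s=\min\{1,\varepsilon^{-1}\operatorname{dist}(\cdot,\text{slit})\}$, using coordinate distance. Replace $u$ in the box by
$$\max\{-\phi_s,\ \min\{u\circ\psi_s,\ \phi_s\}\}.$$
The two traces on $\{z=0\}$ agree, so this function is in $H^1$. It equals $u$ near the boundary of the box. It is odd in $u$ and continuous in $(s,u)$. The truncation acts only within distance $\varepsilon$ of the slit, and it adds energy at most $C_n(s+\varepsilon)^n$.

Do this in all boxes, using one parameter $s_i$ for the boxes of $\Sigma_i$. Let $\Lambda_i(s)$ be the union of their lenses. The new energy is at most
$$E_\varepsilon(u)+C'hL+\sum_i\Bigl(C_nJ_i(s_i+\varepsilon)^n-\mu_u(\Lambda_i(s_i))\Bigr),$$
where $C'$ depends only on the boxes. Fix $h$ with $C'hL<\eta/4$.

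For $\mu\in\mathcal C_i$ we have $\mu(\Lambda_i(s))\ge c_nk_0J_is^n$. The lenses are open and increase with $s$. Using a finite grid of values of $s$, we find an open neighborhood $\mathcal U_i$ of the compact set $\mathcal C_i$ on which
$$\mu(\Lambda_i(s))\ge c_nk_0J_is^n-\frac{\eta}{4q}\qquad\text{for all }s\in[0,r].$$

Choose a continuous $\chi_i:\mathcal M_L\to[0,1]$ that vanishes outside $\mathcal U_i$ and equals $1$ on an open set $\mathcal O_i\supset\mathcal C_i$. Define $\Psi u$ using $s_i=r\chi_i(\mu_u)$. These parameters are even in $u$, so $\Psi$ is odd. For small $\varepsilon$,
$$E_\varepsilon(\Psi u)\le E_\varepsilon(u)+\eta-(c_nk_0-C_n)\sum_iJ_is_i^n .$$
Since $J_ir^n\ge c_na_0$, a choice $k_0=k_0(n,a_0)$ ensures $(c_nk_0-C_n)J_ir^n\ge3$. Take $\mathcal O=\bigcup_i\mathcal O_i$. ∎

The second operation is a general position argument. It does not require nondegenerate critical points.

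**Lemma 5.2.** *Fix $I\ge 1$ and a small $\varepsilon$. There are an $I$-family $A$ with $\max_AE_\varepsilon<c_\varepsilon(I)+\varepsilon$ and a time $T$ with the following property. For each $u\in A$ there are a critical point $v$ of index at most $I$ and a time $a\in[2/\varepsilon,T]$ such that*
$$\mathbf d(\mu_{\Phi_tu},\mu_v)<\varepsilon\qquad\text{for all }t\in[a-1/\varepsilon,\ a].\tag{5.1}$$

*Proof.* Work in the separable Banach space $X=C^1(M)$, on which $\Phi_t$ is smooth. The nonlinearity is analytic, so every orbit converges to a critical point [Si]. For fixed $v$ and $a$, (5.1) is an open condition on $u$. By compactness, it suffices to find $A$, compact in $X$, all of whose orbits converge to critical points of index at most $I$. Call an initial value *bad* if its limit has larger index.

Call a closed set $Z\subset X$ *thin* if there are a bounded projection $\Pi$ of rank $I+1$ and a constant $C$ such that
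$$\|\Pi(b-b')\|\le C\|(1-\Pi)(b-b')\|\qquad\text{for all }b,b'\in Z.$$

*Step 1: countably many thin sets cover the bad values.* Let $v$ be a critical point of index greater than $I$. Split $X=X^u\oplus X^c$ into the negative eigenspace of the Hessian and its $L^2$-orthogonal complement. In suitable norms, $D\Phi_1(v)$ expands $X^u$ by at least $\lambda$ and has norm at most $\lambda'$ on $X^c$, where $1<\lambda'<\lambda$.

Consider the open cone $\mathcal K=\{\|w^u\|>\|w^c\|\}$. In a small closed ball $U$ about $v$, a difference of two points that lies in $\mathcal K$ stays in $\mathcal K$ under $\Phi_1$, and its $X^u$-part grows by a fixed factor. Let $Z_U$ be the closed set of points all of whose $\Phi_1$-iterates lie in $U$. Then no two points of $Z_U$ differ by a vector in $\mathcal K$.

The interiors of countably many such balls cover the critical points of index greater than $I$. So countably many sets $\Phi_m^{-1}(Z_U)$, $m\in\mathbb N$, cover the bad values.

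At any $b_0\in X$, the operator $D\Phi_m(b_0)$ has dense range, by backward uniqueness for the adjoint linear parabolic equation. It therefore maps the nonzero vectors of some $(I+1)$-dimensional subspace $X_1$ into $\mathcal K$. If $b\ne b'$ are near $b_0$ and $b-b'$ lies in a narrow cone about $X_1$, then $\Phi_mb-\Phi_mb'\in\mathcal K$. Hence $\Phi_m^{-1}(Z_U)$ is thin near $b_0$. Separability completes Step 1.

*Step 2: avoiding thin sets.* Start with an $I$-family of energy less than $c_\varepsilon(I)+\varepsilon$. Smooth it by the heat kernel, scale it by a factor slightly less than one, and project it to a finite-dimensional space $X_0$ of smooth functions. This can be done so that the image lies in the open set $\{|u|<1,\ E_\varepsilon(u)<c_\varepsilon(I)+\varepsilon\}$.

Take a symmetric polyhedral neighborhood of the image in $X_0$, inside this open set. Let $Y$ be its $I$-skeleton. Restriction to the $I$-skeleton is injective on cohomology in degree $I$, so $Y$ is an $I$-family.

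Let $\ell_1,\dots,\ell_d$ be linear coordinates on $X_0$. For $w\in X^d$, consider the odd map $f_w(y)=y+\sum_k\ell_k(y)w_k$. For some $c>0$, the compact sets $Y_k=Y\cap\{|\ell_k|\ge c\}$ cover $Y$.

For a thin set $Z$, the set of $w$ with $f_w(Y_k)\cap Z\ne\emptyset$ is closed. To see that it has empty interior, replace $w_k$ by $w_k+\xi$, with $\xi$ in the range of $\Pi$. On the set of pairs $(y,\xi)$ with $y\in Y_k$ and $f_w(y)+\ell_k(y)\xi\in Z$, thinness makes $\xi$ a Lipschitz function of $y$. Since $\dim Y\le I$, these $\xi$ form a null set in the $(I+1)$-dimensional range of $\Pi$.

By Baire's theorem, there are arbitrarily small $w$ for which $A=f_w(Y)$ contains no bad value. ∎

## 6. Connected hypersurfaces in the volume spectrum

**Theorem 6.1.** *There is an integer $K_0=K_0(n,a_0)$ with the following property. Assume $N(L)<\infty$ and put $K=3K_0N_s(L)$. Suppose*
$$\omega_{p+K}<L\qquad\text{and}\qquad\omega_{p+K}-\omega_p\le1 .$$
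*Then $m|\Gamma|\in[\omega_p,\omega_{p+K}]$ for some connected minimal hypersurface $\Gamma$ and some integer $m\ge1$.*

*Proof.* Suppose not. Only finitely many numbers $m|\Gamma|$, with $\Gamma$ connected, are at most $L$. So there is $0<\eta<\min\{1,\omega_p\}$ such that $[\omega_p-\eta,\omega_{p+K}]$ contains none of them.

For the attractor $D$ of each trap, choose one component of $\partial D$. List the distinct choices as $\Sigma_1,\dots,\Sigma_q$, so that $q\le3N_s(L)$. Choose $x_i\in\operatorname{reg}\Sigma_i$, and take $\mathcal O$ and $\Psi$ from Lemma 5.1.

*Step 1: selecting a trajectory.* Fix a small $\rho>0$. In each $B_\rho(x_i)$ choose $K_0$ disjoint balls $B_{i,l}$ of radius $c_nK_0^{-1/(n+1)}\rho$. For small $\varepsilon$, take $A$ and $T$ from Lemma 5.2 with $I=p+K$. The set
$$A'=\Bigl\{u\in A:\ \int_{B_{i,l}}\Phi_{T+1}u=0\ \text{ for all }i,l\Bigr\}$$
is defined by at most $K$ odd equations, so it is a $p$-family.

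The odd image $\Psi\Phi_T(A')$ avoids $0$, since $E_\varepsilon(0)\to\infty$. It is therefore a $p$-family too. Hence some $u=u_{\rho,\varepsilon}\in A'$ satisfies $E_\varepsilon(\Psi\Phi_Tu)\ge c_\varepsilon(p)$. For small $\varepsilon$ we have $\max_AE_\varepsilon<c_\varepsilon(p)+2$. Lemma 5.1 then gives
$$E_\varepsilon(\Phi_Tu)\ge c_\varepsilon(p)-\eta,\qquad\mu_{\Phi_Tu}\notin\mathcal O.\tag{6.1}$$
Let $v$ and $a\le T$ be as in (5.1). Since energy decreases along the flow,
$$c_\varepsilon(p)-\eta-\varepsilon\le E_\varepsilon(v)\le c_\varepsilon(p+K)+2\varepsilon.\tag{6.2}$$

*Step 2: high density.* Keep $\rho$ fixed and let $\varepsilon\to0$. Let $\mu^\rho$ be a limit flow of the selected trajectories at the times $T$. By (A3),
$$\mu^\rho_1(\overline B_\rho(x_i))\ge c_nK_0^{1/(n+1)}\rho^n .$$
For a choice of $K_0$ depending only on $n$ and $k_0$, this gives $\Theta(x_i,1+\rho^2;1)\ge k_0$. By (F3), the flow $\mu^\rho$ satisfies
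$$\Theta(x_i,1+\rho^2;s)\ge e^{-C(1+\rho^2-s)}k_0\qquad(s<1).\tag{6.3}$$

Now let $\rho_j\to0$. Choose $\varepsilon_j\to0$ so that the selected trajectory, with time translated by its $T$, satisfies (6.3) up to an error $1/j$ at $s=1-1/l$ for all $l\le j$ and all $i$. Denote the corresponding data by $u_j,v_j,a_j$, and denote the corresponding time $T$ by $b_j$.

Let $\mu$ be a limit flow of $\Phi_tu_j$ at the times $b_j$. It satisfies $\Theta(x_i,1;1-1/l)\ge e^{-C/l}k_0$ for every $l$. Using also (6.1) and the openness of $\mathcal O$, we obtain
$$\Theta(x_i,1)\ge k_0\ \text{ for every }i,\qquad\mu_0\notin\mathcal O.\tag{6.4}$$

*Step 3: contradiction.* By (A2) and (6.2), a subsequence of $\mu_{v_j}$ converges to a stationary integral varifold $V$ with mass in $[\omega_p-\eta,\omega_{p+K}]$. Its support is a minimal hypersurface. By the choice of $\eta$, this support is disconnected. By (S), $V\in\mathcal S_D$ for the attractor $D$ of some trap.

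By (5.1), the times $a_j$ are good for this $D$. Since $b_j\ge a_j$, Proposition 4.3 shows that $\mu$ is split. Some $\Sigma_i$ is a component of $\partial D$, so Lemma 4.4 gives $\mu_0\ge k_0[\Sigma_i]$. Thus $\mu_0\in\mathcal O$, contradicting (6.4). ∎

## 7. Counting

**Lemma 7.1.** *If $N(L)<\infty$ and $\omega_{p+1}<L$, then $\omega_p<\omega_{p+1}$.*

*Proof.* Suppose $\omega_p=\omega_{p+1}$. Choose a small closed ball $B$ disjoint from all connected minimal hypersurfaces of area at most $L$. Let $0\le f\le1$ be smooth, supported in $B$, and equal to $1$ on a smaller ball $B'$. Put $g_\tau=(1-\tau f)g$. Since $n\ge2$, the energy $E^\tau_\varepsilon$ for $g_\tau$ satisfies
$$(1-\tau)^{(n+1)/2}E_\varepsilon(u)\le E^\tau_\varepsilon(u)\le E_\varepsilon(u)-\frac\tau2\,\mu_u(B').$$
Restrict an almost optimal $(p+1)$-family to $\{\int_{B'}u=0\}$. The result is a $p$-family, so (A3) gives a constant $c>0$ with
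$$(1-\tau)^{(n+1)/2}\omega_p\le\omega_p(g_\tau)\le\omega_p-c\tau .$$

By (A2) and (A4), $\omega_p(g_\tau)$ is the mass of a $g_\tau$-minimal hypersurface $\Gamma_\tau$ of index at most $p$, counted with integer multiplicities. If $\Gamma_\tau$ misses $B$, it is also $g$-minimal. Its mass then belongs to a fixed finite set, because $N(L)<\infty$. This is impossible for small $\tau$, since $\omega_p(g_\tau)$ tends to $\omega_p$ strictly from below.

So $\Gamma_\tau$ meets $B$ for all small $\tau$. By (V4), some $g$-minimal hypersurface of area at most $L$ meets $B$. This contradicts the choice of $B$. ∎

*Proof of Theorem 1.1.* Let $L$ be large, and assume $N(L)<\infty$. The sum $\sum_mN(L/m)$ counts the pairs $(m,\Gamma)$ with $\Gamma$ connected and $m|\Gamma|\le L$.

By (A4), there is an integer $p_L\ge cL^{n+1}$ with $\omega_{p_L}<L$. Divide $\{1,\dots,p_L\}$ into $\lfloor p_L/(K+1)\rfloor$ blocks $\{p,\dots,p+K\}$, discarding any remainder. By Lemma 7.1, the corresponding intervals $[\omega_p,\omega_{p+K}]$ are disjoint subsets of $[0,L]$. At most $L$ of them have length greater than one. Each of the others contains a number $m|\Gamma|$ by Theorem 6.1. Hence
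$$\sum_mN(L/m)\ge\frac{p_L}{K+1}-L-1 .$$

By (A2) and (A4), some connected minimal hypersurface has area at most $\omega_1$. So the sum is also at least $\lfloor L/\omega_1\rfloor$, and the term $L+1$ can be absorbed into the left side. Since $K=3K_0N_s(L)$, we conclude that
$$\bigl(1+N_s(L)\bigr)\sum_mN(L/m)\ge cL^{n+1},$$
with $c>0$ depending only on $(M,g)$.

Terms with $m>L/a_0$ vanish. Therefore $(1+N_s(L))\,N(L)\ge ca_0L^n$. After decreasing $c$, this gives $N(L)\ge cL^{n/2}$, and it gives $N(L)\ge cL^n$ when $N_s$ is bounded.

Finally, if $N(L)=o(L^{n+1})$, dominated convergence gives $\sum_mN(L/m)=o(L^{n+1})$. This is impossible when $N_s$ is bounded. ∎
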